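\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pone}{\mathbb{P}^1_{\C}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\st}{st}

\begin{document}

\title[Curves with small isogeny factors in the Schottky locus]
{On curves with small isogeny factors\\ in the Schottky locus}
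\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a non-constant semistable family of $g$-dimensional Jacobians over the projective line with at most $s$ degenerate fibers has a non-constant simple isogeny factor whose dimension tends to infinity with $g$. The base need not be a Shimura curve, and the constant part is arbitrary. For elliptic factors we remove the dependence on $s$: over a base of genus $q$, a non-isotrivial completely decomposable Jacobian has at least $c(q)\log g$ pairwise non-isogenous factors.

The proof shows that the period lattice of a curve contains an almost orthogonal system of vectors. Together with a uniform control of the monodromy, this produces more maps of small degree than Castelnuovo's inequality allows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a smooth projective complex curve, $S\subset Y$ a finite set and $U=Y-S$. Let $A\to U$ be a non-isotrivial principally polarized Abelian scheme of relative dimension $g\geq2$. We say that $A\to U$ \emph{lies generically in the Schottky locus} if its general fiber is the Jacobian of a smooth curve. Our first result is the following.

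\begin{theorem}[Rational curves in the Schottky locus]\label{thm1}
For all integers $s\geq0$ and $d\geq1$ there is a number $B=B(s,d)$ with the following property. Let $Y=\Pone$ and $\#S\leq s$. Assume that $A\to U$ has semistable reduction along $S$ and that all its non-constant simple isogeny factors have dimension at most $d$. If $g>B$, then $A\to U$ does not lie generically in the Schottky locus.
\end{theorem}

Isogenies and factors are taken over the function field $\C(Y)$, and a factor is called constant if it is isogenous to a constant Abelian variety. The word \emph{geometric} refers to an algebraic closure of $\C(Y)$. Nothing is assumed about the constant part of $A$. Theorem \ref{general} extends the result to base curves of any fixed genus, under a rigidity condition which is automatic here.

Kukulies \cite{Ku} proved Theorem \ref{thm1} for Shimura curves with strictly maximal Higgs field. By Viehweg and Zuo \cite{VZ}, such a family is isogenous to $E^g$ for a single modular family $E$ of elliptic curves. So in his case $d=1$, there is one isogeny class of factors, and there is no constant part. His proof bounds $g$ for a fixed non-isotrivial $E\to Y$ defined over a number field, by counting points over a finite field.

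Later work has concentrated on Shimura curves. Lu and Zuo \cite{LZ} state the bound $g\leq11$ for all those with strictly maximal Higgs field. Bouchet, Hanselman, Pieper and Schiavone \cite{BHPS} found a counterexample to a subsequent sharpening \cite{LTZ}, and note that the arguments of \cite{LZ} still exclude curves of Mumford type for large $g$. A recent preprint of Chen \cite{Ch} proves the Coleman--Oort conjecture for $g\geq1000$: no positive-dimensional Shimura subvariety lies generically in the Schottky locus.

These results apply to any family isogenous to $E^g$, since its image in the moduli space lies on a Shimura curve. They do not apply to a family isogenous to $E_1^a\times E_2^b$ with $E_1$ and $E_2$ non-isotrivial and geometrically non-isogenous. Such a family traces out a non-special curve on a Shimura surface, and the Coleman--Oort conjecture excludes the surface but not the curve. Theorem \ref{thm1} covers these families. For them, and for any bounded number of isogeny classes of elliptic factors, we can also dispense with the bound on $\#S$ and with semistability.

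\begin{theorem}[Products of elliptic curves]\label{thm2}
For every $q\geq0$ there is a number $B=B(q)$ with the following property. Let $Y$ have genus at most $q$, and let $A\to U$ be isogenous to a product of elliptic curves over $\C(Y)$ and a constant Abelian variety. Let $m$ be the number of geometric isogeny classes of non-isotrivial elliptic factors. If $A\to U$ lies generically in the Schottky locus, then $g\leq B^m$.
\end{theorem}

Ekedahl and Serre \cite{ES} asked whether curves with completely decomposable Jacobian have bounded genus. Over a fixed finite field the answer is yes \cite{Se}; see \cite{EHR} for explicit bounds. Our theorems are analogues over complex function fields. They fall short of a bound independent of $m$ and $q$, which would settle the question for all non-isotrivial families. Also, our constants are not explicit, so for Shimura curves we do not lower the thresholds quoted above.

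We work over $\C$ throughout. The first step bounds the denominators needed to split the lattice $H^1(A_y,\Z)$ according to the isogeny factors of $A$. Controlling isogenies through the monodromy on torsion points is an idea already used in \cite{Ku}. For Theorem \ref{thm2} we need the geometric Frey--Mazur theorem of Bakker and Tsimerman \cite{BT}, which we supplement by a statement for prime powers.

The second step concerns a single fiber. Buser and Sarnak \cite{BS} discovered that Jacobians have unusually short periods, and Balacheff, Parlier and Sabourau \cite{BPS} found many independent ones. We prove a version for the product of all successive minima, using the low-stretch spanning trees of \cite{EEST}. By the first step, this estimate passes to the lattices of homomorphisms from the Jacobian to its factors. The curve then has a number of independent maps proportional to $g$, each of degree at most a power of $\log g$. For large $g$ this contradicts Castelnuovo's inequality.

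\section{Abelian schemes and their monodromy}\label{sec2}

Fix $y\in U$ and put $\Gamma=\pi_1(U,y)$ and $H=H^1(A_y,\Z)$. We use Deligne's semisimplicity theorem and the theorem of the fixed part \cite[\S4]{De}. Write
$$H_\Q=M_0\oplus M_1\oplus\cdots\oplus M_m,$$
where $M_0$ is the sum of the irreducible subrepresentations with finite image and $M_1,\dots,M_m$ are the remaining isotypic components. Let $e_i$ be the projector onto $M_i$. The Hodge circle acts on $\End_\Gamma(H_\R)$ by algebra automorphisms, so it fixes the central idempotents $e_i$. Hence the $M_i$ are mutually orthogonal sub-Hodge structures. The summand $M_0$ corresponds to the isotrivial part of $A$. Put $M=M_1\oplus\cdots\oplus M_m$.

The following is a geometric form of a condition of Faltings \cite{Fa}.

\begin{definition}[Condition $(*)$]
The family $A\to U$ satisfies $(*)$ if every endomorphism of $M$ commuting with a subgroup of finite index in $\Gamma$ is a morphism of Hodge structures.
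\end{definition}

This condition is preserved by finite base change. If it holds, every irreducible subrepresentation of $M$ is a sub-Hodge structure, and each $M_i$ with $i\geq1$ corresponds to a power of one simple factor $A_i$ of $A$.

\begin{proposition}[Degenerating factors]\label{star}
Condition $(*)$ holds if every non-isotrivial simple factor of $A$ has infinite local monodromy at some point of $S$. In particular, it holds in the situations of Theorems \ref{thm1} and \ref{thm2}.
\end{proposition}

\begin{proof}
The rational monodromy representation of a simple factor is isotypic, so its complex irreducible constituents are Galois conjugate. A non-trivial unipotent monodromy operator therefore acts non-trivially on each of them. Thus $M_\C$ has no non-zero unitary subrepresentation, and the same holds for subgroups of finite index. The image of a flat endomorphism of type $(-1,1)$ is a local system on which the flat Hermitian polarization form is definite. It is unitary, hence zero. This proves $(*)$.

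On $\Pone$ the local monodromies generate $\Gamma$. So a non-constant semistable factor has a non-trivial unipotent local monodromy. A non-isotrivial elliptic curve has infinite local monodromy at a pole of its $j$-invariant.
\end{proof}

For Jacobians, $M$ makes up a fixed proportion of the cohomology.

\begin{theorem}[Xiao's bound]\label{xiao}
If $A\to U$ lies generically in the Schottky locus, then $\dim_\Q M\geq(g-1)/3$.
\end{theorem}

\begin{proof}
After a finite base change, $A$ is generically the Jacobian of a non-isotrivial fibered surface and $M_0$ is its fixed part. The fixed part of the Jacobian has dimension at most $(5g+1)/6$ by \cite{Xi}.
\end{proof}

We will measure how far the decomposition of $H_\Q$ is from being integral as follows.

\begin{definition}[Type of a family]\label{type}
Assume $(*)$. We say that $A\to U$ is \emph{of type $(n,N)$} if for every $i\geq1$ there is a principally polarized Abelian scheme $P_i\to U$ of dimension at most $n$, isogenous to a positive power of $A_i$, such that with $L_i=H^1(P_{i,y},\Z)$:
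\begin{enumerate}
\item[(i)] $Ne_i$ preserves $H$;
\item[(ii)] $N\pi_i$ preserves $\Hom(L_i,H)$, where $\pi_i$ is the equivariant projector of $\Hom(L_i,H)_\Q$ onto its $\Gamma$-invariants.
\end{enumerate}
\end{definition}

The definition does not depend on $y$.

\section{Reduction to bounded denominators}

In this section we bound the type of the families in our theorems. The fibers need not be Jacobians. We begin with the case where $\#S$ is bounded, using a version of the boundedness argument of \cite{Fa} in which the base varies.

\begin{proposition}[Finiteness of monodromy groups]\label{finite}
Fix $q$, $s$, $n$ and a level $k\geq3$. Consider principally polarized Abelian schemes $P\to Y-S$ of dimension at most $n$ with a full level-$k$ structure, where $g(Y)\leq q$ and $\#S\leq s$.
\begin{enumerate}
\item[(i)] Their monodromy groups form finitely many conjugacy classes of subgroups of the groups $\GL_{2j}(\Z)$, $j\leq n$.
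\item[(ii)] The number of isomorphism classes of their local systems on a given $Y-S$ is bounded in terms of $q,s,n,k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may fix $g(Y)$, $\#S$ and $\dim P$. All pairs $(Y,S)$ occur in one family of smooth pointed curves over a base $\mathcal B$ of finite type. The level structure makes $P$ semistable. By the Arakelov inequality \cite{Fa}, its Hodge bundle has bounded degree. So the induced map from $Y$ to the Satake compactification of the fine moduli space has bounded degree with respect to a fixed ample line bundle \cite[Ch.~V]{FC}.

Such maps are parameterized by a scheme of finite type over $\mathcal B$. Those sending $Y-S$ to the interior form a constructible subset, which we partition into finitely many smooth connected varieties $T$. Over each $T$ the punctured curves form a topological fiber bundle, whose total space carries the pull-back of the universal local system. The monodromy group is therefore constant along $T$ up to conjugacy. This proves (i). The fibers of $T\to\mathcal B$ have a bounded number of connected components, and along each component both the curve and the isomorphism class of the local system are constant. This proves (ii).
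\end{proof}

\begin{corollary}[Denominators for a bounded bad locus]\label{type1}
Given $q,s,d$ there is an integer $N$ with the following property. Assume that $g(Y)\leq q$, $\#S\leq s$, that $A\to U$ satisfies $(*)$, and that its non-constant simple factors have dimension at most $d$. Then $A$ is of type $(8d,N)$ over a finite \'etale covering of $U$.
\end{corollary}

\begin{proof}
Pass to the covering defined by the intersection of the kernels of all homomorphisms $\Gamma\to\GL_{2d}(\Z/3)$. Its degree is bounded, so $q$ and $s$ remain bounded. The isotrivial factors become constant, and we may take the $A_i$ to have constant $3$-torsion. By Zarhin's trick, $P_i=(A_i\times A_i^\vee)^4$ has a principal polarization. Proposition \ref{finite}(ii) bounds the number $m$ of the $P_i$.

Let $P_0$ be a constant elliptic curve with lattice $L_0$, and let $R$ be the image of $\Z[\Gamma]$ in $\End(L_0\oplus\cdots\oplus L_m)$. Then $R$ is an order in a semisimple $\Q$-algebra, and $\Z[\Gamma]$ acts on $H$ through $R$. Proposition \ref{finite}(i), applied to $P_0\times\cdots\times P_m$, leaves finitely many possibilities for the ring $R$. Let $R^\#$ be the dual of $R$ under the trace form of the regular representation. We can choose $N$, depending only on $q,s,d$, with $NR^\#\subset R$.

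For $a\in R$, the trace of $e_ia$ is the trace of $a$ on the lattice $e_iR$. Hence $e_i\in R^\#$, which gives condition (i) of Definition \ref{type}. If $(a_j)$ is a basis of $R$ and $(a_j^*)$ is the dual basis, then
\begin{equation}\label{projector}
\pi_i(\varphi)=\sum_j a_j\circ\varphi\circ a_j^*.
\end{equation}
Indeed, the right side is independent of the basis. Computing with matrix units of $R\otimes\C$ shows that it fixes the equivariant maps and kills all maps $a\varphi-\varphi a$. Formula \eqref{projector} gives condition (ii).
\end{proof}

For the rest of this section $g(Y)\leq q$, but $S$ is arbitrary. We write $\varepsilon_{ab}$ for the $2\times2$ matrix units. The next statement is well known; compare \cite{CH}.

\begin{proposition}[Uniform open image]\label{open}
There is an integer $N_0=N_0(q)$ such that, for every non-isotrivial elliptic curve over $U$ with monodromy $\rho$, the closure of $\rho(\Gamma)$ in $\SL_2(\widehat\Z)$ contains the kernel of reduction modulo $N_0$.
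\end{proposition}

\begin{proof}
For any $N$, the inverse image in $\SL_2(\Z)$ of $\pm\rho(\Gamma)$ modulo $N$ is a congruence subgroup whose modular curve is dominated by $Y$. There are only finitely many congruence subgroups of genus at most $q$ \cite{Th}. So the closure of $\pm\rho(\Gamma)$ contains a principal congruence subgroup $K$ of $\SL_2(\widehat\Z)$ depending only on $q$. Being topologically finitely generated, $K$ has finitely many open subgroups of index two.
\end{proof}

Let $\Gamma'$ be the kernel of $\Gamma\to H_1(U,\Z/12)$, and put $N_1=(12N_0)^2$. As $\Gamma'$ contains all twelfth powers, the closure of $\rho(\Gamma')$ contains $1+12N_0\varepsilon_{12}$ and $1+12N_0\varepsilon_{21}$. Consequently
\begin{equation}\label{span}
\rho(\Z[\Gamma'])\supset N_1\Mat_2(\Z),
\qquad
\gcd_{\gamma\in\Gamma'}\big(\tr\rho(\gamma)-2\big)\ \big|\ N_1 .
\end{equation}
It remains to bound congruences between two different elliptic curves.

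\begin{theorem}[Geometric Frey--Mazur theorem]\label{bt}
There is a number $p_0(q)$ such that two non-isotrivial elliptic curves over $U$ are isogenous if their $p$-torsion local systems are isomorphic for some prime $p>p_0(q)$.
\end{theorem}

\begin{proof}
This is the main theorem of \cite{BT}. The bound there depends only on the gonality of $Y$.
\end{proof}

\begin{proposition}[Powers of a fixed prime]\label{power}
Fix a prime $\ell$. Let $E_1,E_2$ be non-isotrivial, geometrically non-isogenous elliptic curves over $U$. If $E_1[N]\cong E_2[N]$ for a power $N$ of $\ell$, then $N$ is bounded in terms of $q$ and $\ell$.
\end{proposition}

\begin{proof}
Assume $N\geq12$, and let $X=X(N)$ be the compact connected modular curve. The group $G=\SL_2(\Z/N)/\pm1$ acts on $X$, and
$$\tfrac38N^3\leq|G|\leq\tfrac12N^3,\qquad 2g(X)-2=|G|\big(\tfrac16-\tfrac1N\big).$$
Choose oriented bases for the two lattices. Then $\rho_2\equiv\alpha\rho_1\alpha^{-1}$ modulo $N$ for some $\alpha\in\GL_2(\Z/N)$. Let $\gamma\in G$ act on $X\times X$ by $(\gamma,\alpha\gamma\alpha^{-1})$. The two period maps define an irreducible curve $Z_N\subset X\times X$. Let $D_N$ be the larger of the degrees of its projections. We will show that $D_N=O(N^2)$, and then that $D_N$ is at least a constant multiple of $N^3$.

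\emph{Stabilizers.} Let $b_x$ be the order of the stabilizer of $x\in X\times X$. We claim that
\begin{equation}\label{stab}
\sum_x(b_x-1)^2=O(N^5)
\end{equation}
with an absolute constant. If $b_x>1$, each coordinate of $x$ is a cusp or lies over $j=0$ or $j=1728$.

Suppose one coordinate lies over $0$ or $1728$. There are at most $|G|$ choices for it, and $b_x\leq3$. A generator of its stabilizer is non-scalar modulo $\ell$. Such a matrix commutes with exactly $N^2$ matrices modulo $N$, so its centralizer in $G$ has order at most $N^2$. The number of its fixed points on any orbit is at most this order, and $X$ has three non-free orbits. Hence there are at most $3N^2$ choices for the other coordinate. These points contribute $O(N^5)$.

Suppose both coordinates are cusps. The cusps are the primitive vectors of $(\Z/N)^2$ up to sign, so there are at most $N^2$ choices for the first. If $b_x=b$, then $b\mid N$, and the second cusp $\pm v$ is fixed by $1+(N/b)u$. Here $u$ is a conjugate of $\varepsilon_{12}$ determined by the first cusp. The equation $(N/b)uv=-2v$ would give $2uv=0$ and then $4v=0$, which is impossible. Thus $uv\equiv0$ modulo $b$, leaving at most $N^2/b$ choices. These points contribute at most $N^4\sum_{b\mid N}b\leq2N^5$. This proves \eqref{stab}.

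\emph{The upper bound.} Write $Z=Z_N$ and $D=D_N$, and let $\mu_x$ be the multiplicity of $Z$ at $x$. The Hodge index theorem gives $Z^2\leq2D^2$. By adjunction,
\begin{equation}\label{adj}
\sum_{x\in Z}(\mu_x-1)^2\leq2p_a(Z)\leq2D^2+DN^3 .
\end{equation}
The image of $\Gamma$ in $G$ acts faithfully on the normalization $\widetilde Z$. The quotient is dominated by $Y$, so it has genus at most $q$. Apply the Hurwitz formula to a projection of degree $D$ and to this quotient map. Since $Z$ has at most $\mu_x$ branches at $x$, we get
$$\frac{DN^3}{32}\leq2g(\widetilde Z)-2\leq qN^3+\sum_{x\in Z}\mu_x(b_x-1).$$
By \eqref{stab}, \eqref{adj} and the Cauchy--Schwarz inequality, the sum is
$$O\big(N^5+N^{5/2}D+N^4\sqrt D\big).$$
For $N$ above an absolute constant, the term $N^{5/2}D$ can be absorbed in the left side. We conclude that there is a power $N_*\geq12$ of $\ell$, depending only on $\ell$, such that
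\begin{equation}\label{upper}
D_N\leq c_1(q+N^2)\qquad\text{for }N\geq N_*,
\end{equation}
with $c_1$ absolute.

\emph{The lower bound.} Let $N\geq N_*$. We also have $E_1[N_*]\cong E_2[N_*]$, so \eqref{upper} bounds the bidegree of $Z_{N_*}$. Hence its normalization has bounded genus and a bounded number of points over the cusps. Away from these points it carries the two pull-backs of the universal elliptic curve of level $N_*$. By Proposition \ref{finite}(i), the monodromy group $\Delta\subset\SL_2(\Z)^2$ of their product lies in one of finitely many conjugacy classes in $\GL_4(\Z)$, depending only on $q$ and $\ell$.

The two elliptic curves are non-isotrivial and geometrically non-isogenous. By Goursat's lemma and Proposition \ref{star}, $\Delta$ is Zariski dense in $\SL_2\times\SL_2$. The Lie algebra of its $\ell$-adic closure is then an ideal with non-zero projection to both factors, so this closure is open. By the finiteness just noted, the image of $\Delta$ modulo $N$ has order at least $c_2N^6$, where $c_2=c_2(q,\ell)>0$. This order is the degree of $Z_N\to Z_{N_*}$. As $X(N)\to X(N_*)$ has degree at most $N^3$, we obtain $D_N\geq c_2N^3$. Together with \eqref{upper}, this bounds $N$.
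\end{proof}

\begin{corollary}[Congruences of traces]\label{traces}
Let $E_1,E_2$ be non-isotrivial, geometrically non-isogenous elliptic curves over $U$. The greatest common divisor of the integers $\tr\rho_1(\gamma)-\tr\rho_2(\gamma)$, $\gamma\in\Gamma'$, divides a positive integer depending only on $q$.
\end{corollary}

\begin{proof}
Let $\ell^\nu$ divide all these integers, and let $\ell^a$ be the exact power of $\ell$ dividing $N_1$. Assume $\ell^{\nu-6a}\geq3$. We show that $E_1[\ell^{\nu-6a}]\cong E_2[\ell^{\nu-6a}]$ after changing $E_2$ by an isogeny and a quadratic twist. Theorem \ref{bt} then bounds $\ell$, and Proposition \ref{power} bounds $\nu$.

Let $T_1,T_2$ be the $\ell$-adic lattices, and let $R_1,R_2$ be the images of $\Z_\ell[\Gamma']$ in their endomorphism rings. By \eqref{span}, $R_i\supset\ell^a\End(T_i)$. If $\rho_1(x)=0$, then $\tr\rho_2(xz)\equiv0$ modulo $\ell^\nu$ for all $z\in\Z_\ell[\Gamma']$, so $\rho_2(x)\equiv0$ modulo $\ell^{\nu-a}$. Thus $T_2/\ell^{\nu-a}$ is an $R_1$-module.

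The matrices in $\ell^a\End(T_1)$ with zero second column form a left ideal of $R_1$ isomorphic to $T_1$. It contains $\ell^a\varepsilon_{11}$, whose action on $T_2/\ell^{a+1}$ is non-zero because its trace is. Applying this ideal to a suitable vector gives a $\Gamma'$-equivariant map $T_1\to T_2/\ell^{\nu-a}$ that is not divisible by $\ell^{a+1}$. Lift it and divide by the largest possible power of $\ell$. We get $\varphi:T_1\to T_2$, not divisible by $\ell$, which is $\Gamma'$-equivariant modulo $\ell^{\nu-2a}$.

The module $\varphi T_1+\ell^{\nu-2a}T_2$ is stable under $R_2$ and contains a primitive vector, so it contains $\ell^aT_2$. By Nakayama's lemma, $\varphi T_1\supset\ell^aT_2$. Hence $\rho_2'=\varphi^{-1}\rho_2\varphi$ agrees with $\rho_1$ on $\Gamma'$ modulo $\ell^{\nu-3a}$.

Now let $\gamma\in\Gamma$ and $w=\rho_1(\gamma)^{-1}\rho_2'(\gamma)\in\ell^{-a}\End(T_1)$. As $\Gamma'$ is normal, $w$ commutes with $R_1$ modulo $\ell^{\nu-4a}$. So $w$ is scalar modulo $\ell^{\nu-5a}$. Since $\det w=1$, it follows that $w$ is integral and $w\equiv\pm1$ modulo $\ell^{\nu-6a}$; for $\ell=2$ we use $a\geq1$. Thus $\varphi T_1$ is a $\Gamma$-stable lattice and defines a curve isogenous to $E_2$. The signs form a quadratic character of $\Gamma$, which gives the required twist.
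\end{proof}

\begin{corollary}[Denominators for elliptic factors]\label{type2}
Let $A\to U$ be isogenous to a product as in Theorem \ref{thm2}. Over the covering defined by $\Gamma'$ it is of type $(1,N)$, with $N\leq c(q)^m$.
\end{corollary}

\begin{proof}
On this covering the isotrivial elliptic factors become constant, and geometrically isogenous non-isotrivial factors become isogenous. So $\Gamma'$ acts trivially on $M_0$, and its remaining isotypic components $M_1,\dots,M_m$ correspond to representatives $E_1,\dots,E_m$ of the geometric isogeny classes. Take $P_i=E_i$, and let $\rho_0$ be the trivial representation of rank two.

Fix $i\geq1$ and $j\neq i$. For $\gamma\in\Gamma'$, the element $\gamma+\gamma^{-1}-\tr\rho_j(\gamma)$ kills $M_j$ and acts on $M_i$ as the integer $\tr\rho_i(\gamma)-\tr\rho_j(\gamma)$. By \eqref{span} and Corollary \ref{traces}, an integral combination of these elements acts on $M_i$ as a positive integer $N_2$ depending only on $q$. The product of these combinations over all $j\neq i$ acts on $H$ as $N_2^me_i$.

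The algebra $\Q[\Gamma']$ acts on $M_i$ through $\End(L_i)_\Q=\Mat_2(\Q)$, and
$$\pi_i(\varphi)=\tfrac12\sum_{a,b}\varepsilon_{ab}\,e_i\,\varphi\,\varepsilon_{ba}.$$
By \eqref{span}, $N_1\varepsilon_{ab}$ preserves $H\cap M_i$. So we can take $N=2N_1N_2^m$.
\end{proof}

\section{The period lattice of a curve}

Let $\Lambda$ be a Euclidean lattice of rank $k$, with successive minima $\lambda_1,\dots,\lambda_k$ and covolume $\vol(\Lambda)$. Its \emph{defect} is
$$\df(\Lambda)=\frac{\lambda_1\cdots\lambda_k}{\vol(\Lambda)}.$$
The numerator is the smallest product of the lengths of $k$ linearly independent vectors of $\Lambda$.

\begin{proposition}[Properties of the defect]\label{defect}\
\begin{enumerate}
\item[(i)] $1\leq\df(\Lambda)\leq c(k)$.
\item[(ii)] If $N\Lambda\subset\Lambda'\subset\Lambda$, then $\df(\Lambda')\leq N^k\df(\Lambda)$.
\item[(iii)] The defect is multiplicative in orthogonal direct sums.
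\item[(iv)] $\df(\Lambda\otimes\Lambda')\leq\df(\Lambda)^{\rk\Lambda'}\df(\Lambda')^{\rk\Lambda}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is Hadamard's inequality and Minkowski's second theorem. In (ii), each minimum grows by a factor of at most $N$ and the covolume does not decrease. The minima of an orthogonal sum are those of its summands, which gives (iii). For (iv), take tensor products of vectors realizing the minima.
\end{proof}

For a typical lattice of large rank $k$, the $k$-th root of the defect is of order $\sqrt k$. We show that it is much smaller for the period lattice of a curve.

Consider a finite connected graph whose edges $e$ have lengths $w_e>0$. Given a spanning tree $T$, the \emph{stretch} $\st_T(e)$ is the distance in $T$ between the ends of $e$, divided by $w_e$.

\begin{theorem}[Low-stretch spanning trees]\label{tree}
Every such graph with $k\geq2$ edges has a spanning tree $T$ with $\sum_e\st_T(e)\leq c\,k\log^3k$, where $c$ is absolute.
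\end{theorem}

\begin{proof}
See \cite{EEST}, where the average stretch $O(\log^2v\log\log v)$ is obtained for graphs with $v$ vertices.
\end{proof}

\begin{theorem}[Defect of a period lattice]\label{period}
There is an absolute constant $c$ such that for every smooth projective complex curve $C$ of genus $g\geq2$, the lattice $H^1(C,\Z)$ with its Hodge norm satisfies
$$\df\big(H^1(C,\Z)\big)\leq(c\log^3g)^g.$$
\end{theorem}

\begin{proof}
All constants in this proof are absolute. Identify $H^1(C,\Z)$ with $H_1(C,\Z)$ by Poincar\'e duality. The covolume is $1$, and
$$\|z\|=\sup\Big\{\Big|\int_z\omega\Big|\ :\ \omega\text{ real harmonic},\ \int_C|\omega|^2=1\Big\}.$$
We have to find $2g$ independent classes whose norms have a small product.

Give $C$ its hyperbolic metric. Let $\sigma_j$ be the simple closed geodesics of length $l_j\leq1/2$. By the collar theorem \cite[\S4.1]{Bu}, there are at most $3g-3$ of them, and they have disjoint collars whose boundary curves have length greater than $2$. In the collar of $\sigma_j$, let $K_j$ be the open cylinder bounded by the two equidistant curves of length $1$. It is conformal to a flat cylinder of circumference $1$ and height
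$$h_j=\frac{2}{l_j}\arccos l_j\geq1 .$$
In these flat coordinates, the full collar extends $K_j$ by at least $1/3$ at each end. Averaging over the parallel circles of $K_j$ gives
\begin{equation}\label{core}
\|\sigma_j\|^2\leq1/h_j .
\end{equation}

On $C_0=C-\bigcup K_j$ the injectivity radius of $C$ has an absolute positive lower bound. Fix a sufficiently small absolute $r>0$ and a maximal $r$-separated subset of $C_0$. This is the vertex set of a graph $\mathcal G$. Join vertices at distance less than $3r$ by the shortest geodesic, and give these edges the length $w_e=1$. For each $j$ add one further edge $f_j$, of length $w_{f_j}=h_j$. It crosses $K_j$ perpendicularly to $\sigma_j$ and is joined at both ends to a nearest vertex.

Comparison of areas shows that $\mathcal G$ has bounded valence and $O(g)$ edges. Every path in $C$ with ends in $C_0$ is homotopic to a succession of paths in $C_0$ and of the chosen crossings. Paths in $C_0$ can be approximated by edge paths. So $\mathcal G$ is connected, and $H_1(\mathcal G,\Z)\to H_1(C,\Z)$ is surjective. The only edge meeting $\sigma_j$ is $f_j$, which crosses it once.

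Let $O_e$ be the full collar of $\sigma_j$ if $e=f_j$, and the $r$-neighborhood of $e$ otherwise. Each point of $C$ lies in a bounded number of these sets. For a harmonic form $\omega$ we have
$$\Big|\int_e\omega\Big|^2\leq c\,w_e\int_{O_e}|\omega|^2 .$$
For the short edges, and the two end segments of $f_j$, this is the mean value inequality. Along the crossing of $K_j$, apply the mean value inequality in flat discs of radius $1/4$, integrate, and use Cauchy--Schwarz. A further application of Cauchy--Schwarz shows that every simple cycle $z$ in $\mathcal G$ satisfies $\|z\|^2\leq c\sum_{e\in z}w_e$.

Choose $T$ as in Theorem \ref{tree}. For $e\notin T$ let $z_e$ be the simple cycle in $T\cup\{e\}$. Then
\begin{equation}\label{cycle}
\|z_e\|^2\leq c\,w_e\big(1+\st_T(e)\big).
\end{equation}
Let $W\subset H_1(C,\R)$ be the span of the $\sigma_j$. Choose a set $I$ of edges outside $T$ such that the $z_e$, $e\in I$, form a basis of $H_1(C,\R)/W$. If $f_j\in I$, then $\sigma_j$ has intersection number $\pm1$ with $z_{f_j}$ and $0$ with all other $z_e$. So the $\sigma_j$ with $f_j\in I$ are linearly independent. Extend them by other $\sigma_j$ to a basis of $W$.

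Together with the $z_e$, $e\in I$, we now have $2g$ independent integral classes. In the product of their squared norms, each factor $w_{f_j}=h_j$ from \eqref{cycle} cancels against \eqref{core}. The remaining $\sigma_j$ have norm at most $1$. By the inequality of arithmetic and geometric means, the product is at most
$$\prod_{e\in I}c\big(1+\st_T(e)\big)
\leq c^{2g}\Big(1+\frac1{2g}\sum_e\st_T(e)\Big)^{2g}
\leq(c'\log^3g)^{2g}.$$
Taking square roots finishes the proof.
\end{proof}

The estimate is uniform as $C$ degenerates. This matters because we have no control over the position of our fibers in the moduli space.

\section{Bounding the genus}

We first record that maps of small degree cannot detect much of the cohomology of a curve.

\begin{proposition}[Maps of small degree]\label{castelnuovo}
Let $f_k:C\to(P_k,\Theta_k)$ be finitely many non-constant maps from a smooth projective curve to principally polarized Abelian varieties, with $\deg f_k^*\Theta_k\leq D$. Then the subspaces $f_k^*H^1(P_k,\Q)$ span a space of dimension at most $18D^2$.
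\end{proposition}

\begin{proof}
Let $F\subset\C(C)$ be the compositum of the function fields of the images. As $3\Theta_k$ is very ample, $F$ is generated by non-constant functions $x_1,x_2,\dots$ of degree at most $3D$ on $C$. Let $F_j=\C(x_1,\dots,x_j)$ have genus $g_j$ and index $n_j$ in $\C(C)$. Castelnuovo's inequality \cite[Thm.~3.11.3]{St} for $F_{j+1}=F_j\cdot\C(x_{j+1})$ gives
$$g_{j+1}\leq\frac{n_j}{n_{j+1}}\,g_j+\Big(\frac{n_j}{n_{j+1}}-1\Big)\cdot3D .$$
So $n_{j+1}g_{j+1}\leq n_jg_j+3D(n_j-n_{j+1})$. Since $g_1=0$ and $n_1\leq3D$, the field $F$ has genus at most $9D^2$. All the $f_k$ factor through its smooth projective curve.
\end{proof}

\begin{theorem}[The type bounds the genus]\label{bound}
For every $n$ there is a constant $c(n)$ such that, if $A\to U$ is of type $(n,N)$ and lies generically in the Schottky locus, then
$$g\leq\big(c(n)N\big)^{c(n)}.$$
\end{theorem}

\begin{proof}
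The letter $c$ denotes constants depending only on $n$. Choose $y$ such that $A_y$ is the Jacobian of a smooth curve $C$. Equip $H$, the $L_i$ and the lattices $\Hom(L_i,H)$ with their Hodge norms at $y$. Put
$$H_i=H\cap M_i\quad(i\geq0),\qquad\Lambda_i=\Hom_\Gamma(L_i,H)\quad(i\geq1).$$
By $(*)$, the elements of $\Lambda_i$ are morphisms of Hodge structures.

The principal polarizations induce a $\Gamma$-invariant unimodular symmetric form $Q$ on $\Hom(L_i,H)$. If one argument lies in $\Lambda_i$, then $Q$ agrees with the Hodge inner product. Therefore $\pi_i$ is an orthogonal projector for both forms, and non-zero elements of $\Lambda_i$ have norm at least $1$. Since $\Lambda_i$ is primitive, its dual lattice is $\pi_i\Hom(L_i,H)$, which lies in $N^{-1}\Lambda_i$. Hence
\begin{equation}\label{volume}
\vol(\Lambda_i)\leq N^{\rk\Lambda_i/2}\leq N^{n\rk H_i}.
\end{equation}

Next we bound the defects, using Proposition \ref{defect}. The orthogonal sum of the $H_i$ contains $NH$. So Theorem \ref{period} gives
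\begin{equation}\label{def1}
\prod_{i\geq1}\df(H_i)\leq N^{2g}(c\log^3g)^g .
\end{equation}
Likewise, the orthogonal sum of $\Lambda_i$ and the kernel of $\pi_i$ in $\Hom(L_i,H_i)$ contains $N\Hom(L_i,H_i)$. As $\rk L_i\leq2n$, we get
\begin{equation}\label{def2}
\df(\Lambda_i)\leq N^{2n\rk H_i}\df(L_i^\vee\otimes H_i)
\leq(cN^{2n})^{\rk H_i}\df(H_i)^{2n}.
\end{equation}
By \eqref{volume}, \eqref{def1} and \eqref{def2}, the product of all successive minima of all the $\Lambda_i$ is at most $(cN\log g)^{10ng}$.

Let $t=\sum_i\rk\Lambda_i$ be the number of these minima. It is at least the number of irreducible summands of $M$, each of which has dimension at most $2n$. Theorem \ref{xiao} gives
$$t\geq\frac{g-1}{6n}\geq\frac{g}{12n}.$$
All minima are at least $1$. Therefore at least $t/2$ of them are at most
$$\Xi=(cN\log g)^{240n^2}.$$
Choose linearly independent vectors realizing these small minima.

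Each chosen $\varphi\in\Lambda_i$ is an integral morphism of Hodge structures. So $\varphi=f^*$ for a non-constant map $f:C\to P_{i,y}$. Computing in an orthonormal symplectic basis of $L_i\otimes\R$ gives
$$\deg f^*\Theta=\tfrac12\|\varphi\|^2\leq\Xi^2 .$$
By Proposition \ref{castelnuovo}, the images of all chosen vectors lie in a subspace $V\subset H_\Q$ of dimension at most $18\Xi^4$. The vectors are independent elements of $\bigoplus_i\Hom(L_i,V\cap M_i)$, a space of dimension at most $2n\dim V$. Thus
$$\frac{g}{24n}\leq\frac t2\leq36n\,(cN\log g)^{960n^2}.$$
Since $(\log g)^{960n^2}\leq c\sqrt g$, the assertion follows.
\end{proof}

\section{Conclusion}

We can now prove the theorems of the introduction, starting with the form of Theorem \ref{thm1} for an arbitrary base curve.

\begin{theorem}[Uniform bound for small factors]\label{general}
For all $q,s,d$ there is a number $B=B(q,s,d)$ with the following property. Let $g(Y)\leq q$ and $\#S\leq s$. Assume that $A\to U$ satisfies $(*)$ and that its non-constant simple factors have dimension at most $d$. If $A\to U$ lies generically in the Schottky locus, then $g\leq B$.
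\end{theorem}

\begin{proof}
By Corollary \ref{type1}, the family is of type $(8d,N)$ over a finite covering, with $N$ depending only on $q,s,d$. It still lies generically in the Schottky locus, so Theorem \ref{bound} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Condition $(*)$ holds by Proposition \ref{star}. Take the bound $B(0,s,d)$ of Theorem \ref{general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Again $(*)$ holds by Proposition \ref{star}. By Corollary \ref{type2}, the family is of type $(1,N)$ over a finite covering, with $N\leq c(q)^m$. Theorem \ref{bound} gives $g\leq(cN)^c$ with $c$ absolute. As $m\geq1$, this is at most $B(q)^m$.
\end{proof}

Applied to the Jacobian of a curve over $\C(Y)$, Theorem \ref{thm2} gives the following statement, in which the places of bad reduction do not appear.

\begin{corollary}[Completely decomposable Jacobians]
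For every $q$ there is a constant $c(q)>0$ with the following property. Let $C$ be a non-isotrivial curve of genus $g\geq2$ over the function field $K$ of a complex curve of genus at most $q$. If the Jacobian of $C$ is $K$-isogenous to a product of elliptic curves, then at least $c(q)\log g$ of these are non-isotrivial and pairwise non-isogenous over $\overline K$. \qed
\end{corollary}

The number $m$ enters the proof only in Corollary \ref{type2}, where one isogeny class is separated from the others one at a time. We do not know how to remove it.

\end{document}
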